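\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{microtype}
\usepackage{enumitem}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\newcommand{\RR}{\mathbb{R}}
\renewcommand{\SS}{\mathbb{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\tO}{\widetilde{O}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\viol}{viol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\comp}{comp}

\begin{document}

\title[Low rank path following for general SDPs]
{On low rank path following\\ for general semidefinite programs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A semidefinite program (SDP) with an $n\times n$ variable and $m$ constraints has a solution $X=YY^T$ whose rank is bounded in terms of $m$ alone.
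The Burer-Monteiro method exploits this, but its general guarantees need generic or perturbed data.
We give a path following method that keeps $X$ in factored form, with $\tO(m)$ columns, and solves an arbitrary SDP to accuracy~$\varepsilon$ in $\tO(\sqrt m\log(1/\varepsilon))$ iterations.
It rests on an explicit self-concordant barrier with parameter $O(m\log^2 n)$ for spectrahedra of dimension~$m$.
This parameter is optimal up to the logarithmic factor, and it extends a theorem of Lee and Sidford from linear to semidefinite programming.
For dense SDPs with $m\le\sqrt n$ we also improve the known running times.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

We study the \emph{semidefinite program} (SDP)
\begin{equation}\label{eq:sdp}\tag{\textit{SDP}}
\min_{X\in\SS^n_+}\; C\bullet X
\quad\text{such that}\quad
\begin{aligned}
A_i\bullet X&=b_i &&(1\le i\le m_1),\\
A_i\bullet X&\ge b_i &&(m_1<i\le m).
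\end{aligned}
\end{equation}
Here $C,A_1,\dots,A_m$ lie in the space $\SS^n$ of symmetric matrices, $n\ge2$, and $\SS^n_+$ is the positive semidefinite (PSD) cone.
Block diagonal data cover problems with several PSD variables.
We suppose that the optimal value, denoted $\val$, is attained.
We write $\cA(X):=(A_i\bullet X)_i$ and $\cA^*(\lambda):=\sum_i\lambda_iA_i$, and we call $S(\lambda):=C-\cA^*(\lambda)$ the \emph{slack} matrix.

Let $\tau(r):=\binom{r+1}2$.
By a theorem of Barvinok~\cite{Barvinok} and Pataki~\cite{Pataki}, some optimal solution has a rank $r$ with $\tau(r)\le m$, however large $n$ is.
The Burer-Monteiro method~\cite{BM} therefore substitutes $X=YY^T$, with $Y\in\RR^{n\times p}$, and applies local optimization to~$Y$.
If $\tau(p)>m$ and $C$ is generic, then all 2nd-order critical points of the factored problem are optimal.
This is due to Boumal et al.~\cite{BVB} for smooth equality-constrained problems, and to Cifuentes~\cite{Cifuentes} for general SDPs.
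The latter paper raises the goal of polynomial time guarantees for arbitrary SDPs.

Behind this goal lies a basic question.
The rank of the solution is governed by $m$ and not by~$n$.
Is there a Newton-type method, valid for all data, whose rank and number of steps are also governed by~$m$?
Local optimization can fail on nongeneric data~\cite{OSV}, and its smoothed complexity bound~\cite{CM} is polynomial in the inverse of the perturbation size.
Interior point methods need no genericity, and reach accuracy $\varepsilon$ in $O(\sqrt\nu\log(1/\varepsilon))$ steps, where $\nu$ is the parameter of the barrier.
However, the usual barrier has $\nu=n$, and the best one known to be computable by linear algebra has $\nu=O(\sqrt{mn})$~\cite{NN,Anstreicher}.

In this paper we give a positive answer.
Theorem~\ref{thm:barrier} provides an explicit barrier for the dual feasible set with $\nu=O(m\log^2n)$.
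In general no barrier can have $\nu<m$.
Theorem~\ref{thm:oracle} shows that the gradient and the Hessian of our barrier can be approximated from one factor $Y$ with $\tO(m)$ columns.
Theorem~\ref{thm:main} concludes that \eqref{eq:sdp} can be solved in
\[
\tO\bigl(\sqrt m\,\log(1/\varepsilon)\bigr)\ \text{ iterations of cost }\ \tO\bigl(n^\omega+m^{\omega-1}n^2\bigr),
\qquad\text{for } m\le n.
\]
Here $\omega\in(2,2.38]$ is any exponent for which $n\times n$ matrices can be multiplied in $O(n^\omega)$ operations, and $\tO$ hides powers of $\log n$ and $\log\log(1/\varepsilon)$.
We only need a bound on the trace of a solution.
Genericity, constraint qualifications and strict complementarity play no role.

We point out the limits of the result.
Our method uses the substitution $X=YY^T$, but it follows a path and is not a local search in~$Y$.
It works with $\tO(m)$ columns, and the Barvinok-Pataki rank is only recovered at the end.
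It improves on the usual barrier only when $m$ is smaller than~$n$.
We count real arithmetic operations, including square roots and Gaussian samples, and we do not analyze bit complexity.

The paper has four further sections.
Section~\ref{sec:prelim} recalls self-concordance and some matrix inequalities.
Section~\ref{sec:barrier} constructs the barrier, Section~\ref{sec:factor} evaluates it with low rank factors, and Section~\ref{sec:general} solves~\eqref{eq:sdp}.

\smallskip
\textbf{Related work.}
The closest result is due to Lee and Sidford~\cite{LS}.
They used Lewis weights~\cite{Lewis} to build a barrier with parameter $O(m\log^5n)$ for polytopes in $\RR^m$ with $n$ facets, and to solve linear programs in $\tO(\sqrt m\log(1/\varepsilon))$ iterations.
Our barrier reduces to theirs for diagonal data.
To our knowledge, no extension to spectrahedra was known.
The universal and entropic barriers~\cite{NN,BE} have parameter $O(m)$ on any convex body, but they are defined by $m$-dimensional integrals.
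The matrix version of the Lewis basis that we use comes from Banach space theory~\cite{TJ,NPS}.
Iterative methods for scalar Lewis weights appear in~\cite{CP,FLPS}.
Our use of convexity along geodesics is borrowed from the theory of scaling problems~\cite{BFGOWW}, and our low rank compression is a form of the trace estimators in~\cite{Hutch,PCK}.

Running times for SDPs were obtained in~\cite{LSW,JLSW,JKLPS}; we compare them with ours in Section~\ref{sec:general}.
Other low rank methods with guarantees include~\cite{DYCTU}, which assumes regularity and has a sublinear rate, and~\cite{LLGY}, which treats products of PSD cones with generic or perturbed costs.

\section{Self-concordant barriers}\label{sec:prelim}

We write $x\lesssim y$ if $x\le cy$ for an absolute constant~$c$.
The operator, Frobenius and Euclidean norms are $\|\cdot\|$, $\|\cdot\|_F$ and $|\cdot|$.

Let $\cD\subset\RR^m$ be open and convex.
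Let $\phi:\cD\to\RR$ be a smooth function with positive definite Hessian, which tends to infinity at each boundary point.
Its \emph{local norm} is $\|h\|_\lambda:=(h^T\nabla^2\phi(\lambda)h)^{1/2}$, and the dual norm is $\|\cdot\|^*_\lambda$.
We call $\phi$ a \emph{$(\kappa,\nu)$-barrier} if, for all $\lambda$ and $h$,
\[
|D^3\phi(\lambda)[h,h,h]|\le2\kappa\|h\|_\lambda^3,
\qquad
\|\nabla\phi(\lambda)\|^*_\lambda\le\sqrt\nu .
\]
This means that $\kappa^2\phi$ is a self-concordant barrier with parameter $\kappa^2\nu$.
On a cube this parameter is always at least~$m$~\cite[Prop.~2.3.6]{NN}.
If $r:=\kappa\|h\|_\lambda<1$, then $\lambda+h\in\cD$ and
\begin{subequations}\label{eq:sc}
\begin{gather}
(1-r)^2\,\nabla^2\phi(\lambda)\preceq\nabla^2\phi(\lambda+h)\preceq(1-r)^{-2}\,\nabla^2\phi(\lambda),\label{eq:sc1}\\
\|\nabla\phi(\lambda+h)-\nabla\phi(\lambda)-\nabla^2\phi(\lambda)h\|^*_\lambda\le\tfrac r{1-r}\|h\|_\lambda .\label{eq:sc2}
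\end{gather}
\end{subequations}
The first bound is \cite[Thm.~2.1.1]{NN}, and the second follows by integration.

We also need three facts about matrices.
Let $T$ be a rectangular matrix and $k$ a positive integer.
\begin{enumerate}[label=(F\arabic*)]
\item\label{f:convex}
If $P,Q$ are symmetric and $T_t:=e^{tP}Te^{tQ}$, then $\tr(T_tT_t^T)^k$ is convex in $t\in\RR$.
Indeed, for complex $t$ the Schatten $2k$-norm of $T_t$ depends only on $\operatorname{Re}t$, so it is log-convex by the three lines theorem.
\item\label{f:lt}
If $P\succeq0$ then $\tr(TPT^T)^k\le\tr\bigl((T^TT)^kP^k\bigr)$.
This is the Lieb-Thirring inequality~\cite{LT}.
\item\label{f:dist}
On positive definite matrices, $\dist(\Sigma,\Sigma'):=\|\log(\Sigma^{-1/2}\Sigma'\Sigma^{-1/2})\|_F$ is the distance of the Riemannian metric $\|\Sigma^{-1/2}\dot\Sigma\,\Sigma^{-1/2}\|_F$, see~\cite[Ch.~6]{Bhatia}.
\end{enumerate}

\section{A barrier for spectrahedra}\label{sec:barrier}

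In this section and the next, $A_1,\dots,A_m$ are linearly independent, so $m\le n^2$, and the set $\cD:=\{\lambda\in\RR^m:S(\lambda)\succ0\}$ is nonempty.
Fix an odd integer $k$ with $2^k\ge32n^2$.
For $\lambda\in\cD$, $S=S(\lambda)$, and a positive definite $\Sigma\in\SS^m$, define
\begin{equation}\label{eq:phi}
\begin{gathered}
F(\lambda,\Sigma):=\frac1k\tr\Bigl(\sum_{i,j}\Sigma_{ij}\,S^{-1}A_iS^{-1}A_j\Bigr)^{k}-\log\det\Sigma,\\
\phi(\lambda):=\min_{\Sigma\succ0}F(\lambda,\Sigma).
\end{gathered}
\end{equation}
Throughout, $\tr(\cdot)^k$ denotes the trace of the $k$-th power.

\begin{theorem}\label{thm:barrier}
The function $\phi$ is a $(\kappa,2m)$-barrier on $\cD$, with $\kappa\lesssim k$.
Hence, for the smallest admissible $k$, a multiple of $\phi$ is a self-concordant barrier with parameter $O(m\log^2n)$.
\end{theorem}

\begin{example}[Polytopes]
If the data are diagonal, then $\cD$ is given by $n$ linear inequalities.
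Up to normalization, $\phi$ is then the $\ell_{2k}$ Lewis weight barrier of~\cite{LS}.
Theorem~\ref{thm:barrier} lowers the bound proved there from $O(m\log^5n)$ to $O(m\log^2n)$.
\end{example}

\begin{example}[Second-order cones]
Let $\cD\subset\RR^m$ be a bounded set given by $\ell$ second-order cone constraints, of total dimension~$n$.
The usual barrier has parameter $2\ell$.
Each constraint says that an arrow matrix is PSD.
So $\cD$ has an explicit barrier with parameter $O(m\log^2n)$, however large $\ell$ is.
\end{example}

We can describe the derivatives of $\phi$ more precisely.
Given $(\lambda,\Sigma)$, choose square matrices $L,V$ with $S(\lambda)=LL^T$ and $\Sigma=VV^T$.
The \emph{frame} of $(\lambda,\Sigma)$ consists of the matrices
\[
\bar A_j:=\sum_iV_{ij}\,L^{-1}A_iL^{-T},
\qquad
T:=[\bar A_1\ \cdots\ \bar A_m]\in\RR^{n\times mn}.
\]
Note that $T(E\otimes Z)T^T=\sum_{i,j}E_{ij}\bar A_iZ\bar A_j$.
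To the frame we attach
\begin{gather*}
M:=TT^T=\sum_j\bar A_j^2,\qquad
B:=M^{(k-1)/2},\qquad
\Phi(Z):=\sum_j\bar A_jZ\bar A_j,\\
K:=\bigl((B\bar A_i)\bullet(B\bar A_j)\bigr)_{i,j}\in\SS^m,\qquad
W:=M^k+\Phi(M^{k-1})\in\SS^n_+ .
\end{gather*}
Observe that $\tr K=\tr M^k=\tr\Phi(M^{k-1})$.
To a direction $h\in\RR^m$ we attach
\[
u:=V^{-1}h,\qquad H:=L^{-1}\cA^*(h)L^{-T}=\sum_ju_j\bar A_j,
\]
so that $S(\lambda+th)=L(I-tH)L^T$.
We have $u^TKu=\|BH\|_F^2$, and the range of $H$ lies in that of $M$.
Hence $K\succ0$.

For positive definite $E\in\SS^m$, definition \eqref{eq:phi} gives
\begin{equation}\label{eq:inner}
F(\lambda,VEV^T)=\tfrac1k\tr\bigl(T(E\otimes I)T^T\bigr)^k-\log\det E-\log\det\Sigma .
\end{equation}
The first term is convex in $E$, and its gradient at $E=I$ is $K$.
By linear independence it is at least a positive multiple of $(\tr E)^k$.
So $F(\lambda,\cdot)$ has compact sublevel sets and positive definite Hessian.
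It thus has a unique minimizer $\Sigma(\lambda)$, which is smooth in $\lambda$ and is characterized by $K=I$.
We call its frame \emph{optimal}, and we set
\[
w_\lambda(h):=(W\bullet H^2)^{1/2},\quad\text{computed in an optimal frame.}
\]
This does not depend on the choice of $L,V$.

\begin{theorem}\label{thm:derivatives}
In an optimal frame, for any $h\in\RR^m$:
\begin{enumerate}[label=(\roman*)]
\item $h\cdot\nabla\phi(\lambda)=W\bullet H$, and $\tr W=2m$;
\item $\frac18\|H\|^2\le w_\lambda(h)^2\le h^T\nabla^2\phi(\lambda)h\lesssim k\,w_\lambda(h)^2$;
\item $|D^3\phi(\lambda)[h,h,h]|\lesssim k\,\|h\|_\lambda^3$;
\item $\|V^{-1}\,D\Sigma(\lambda)[h]\,V^{-T}\|_F\lesssim\|h\|_\lambda$.
\end{enumerate}
\end{theorem}

Let us see that this implies Theorem~\ref{thm:barrier}.
The Hessian is positive definite by~(ii), and the third derivative is bounded in~(iii).
By Cauchy-Schwarz, $|W\bullet H|\le\sqrt{\tr W}\,w_\lambda(h)\le\sqrt{2m}\,\|h\|_\lambda$.
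Finally, let $\lambda+h$ be a boundary point and $0\le t<1$.
At $\lambda+th$ the matrix $I-(1-t)H$ is singular, so $\frac{d^2}{dt^2}\phi(\lambda+th)\ge\frac18(1-t)^{-2}$ by~(ii).
Hence $\phi\to\infty$ along the segment.
By convexity the same holds along any approach to $\lambda+h$, see~\cite[Thm.~7.5]{Rockafellar}.

The proof of Theorem~\ref{thm:derivatives} needs three lemmas.
Fix an optimal frame, a direction $h$, and a matrix $E\in\SS^m$.
Put $w:=w_\lambda(h)$ and $e:=\|E\|_F$.

\begin{lemma}\label{lem:norms}
We have $\tr W=2m$, $\|T\|^2=\|M\|\le2$, $\|H\|\le\sqrt2\,|u|$, and
\[
|u|=\|BH\|_F\le2w,\qquad
\|BT(I\otimes H)\|_F\le w,\qquad
\|BT(E\otimes I)\|_F=e .
\]
\end{lemma}

\begin{proof}
Since $K=I$, the matrices $B\bar A_j$ are orthonormal.
This gives the two displayed equalities.
It also gives $\tr M^k=m\le2^k$, so $\tr W=2m$ and $\|M\|\le2$.
As $H=T(u\otimes I)$, we get $\|H\|\le\sqrt2\,|u|$.
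Next, $\|BT(I\otimes H)\|_F^2=\Phi(M^{k-1})\bullet H^2\le w^2$.
Lastly, $x^{k-1}\le2x^k+2^{1-k}$ for $x\ge0$, so
\[
|u|^2=M^{k-1}\bullet H^2\le2w^2+2^{1-k}n\|H\|^2\le2w^2+\tfrac12|u|^2 .\qedhere
\]
\end{proof}

Let $f(t):=F(\lambda+th,V(I+tE)V^T)$.
Up to a constant, $f(t)$ equals $\frac1k\tr M(t)^k-\log\det(I+tE)$, where
\begin{equation}\label{eq:Mt}
M(t):=(I-tH)^{-1/2}\;T\bigl((I+tE)\otimes(I-tH)^{-1}\bigr)T^T\,(I-tH)^{-1/2}.
\end{equation}
Expand $M(t)=M+tM_1+t^2M_2+t^3M_3+\cdots$, with symmetric coefficients.

\begin{lemma}\label{lem:coefficients}
For $d=1,2,3$ we have $\|M_d\|+\|BM_d\|_F\lesssim(w+e)^d$.
Moreover, $|\tr BM_2B|\lesssim w(w+e)$ and $|\tr BM_3B|\lesssim(w+e)^3$.
\end{lemma}

\begin{proof}
The matrix $M_d$ is a linear combination, with absolute coefficients, of words
\[
Z=H^a\,T\,(E\otimes I)^i(I\otimes H)^j\,T^T H^c,
\qquad a+i+j+c=d,\quad i\in\{0,1\}.
\]
Call $H$, $I\otimes H$ and $E\otimes I$ the \emph{letters} of~$Z$.
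By Lemma~\ref{lem:norms} their operator norms are $O(w)$, $O(w)$ and at most~$e$.
This bounds $\|Z\|$.

Now multiply $B$ by the initial part of $Z$, up to and including its first letter.
The result is $BH$, $BT(I\otimes H)$, $MBH$ or $BT(E\otimes I)$.
The first three have Frobenius norm $O(w)$, and the last has Frobenius norm~$e$.
Bounding the other factors in operator norm gives $\|BZ\|_F\lesssim w^{d-i}e^i$.
If $d\ge2$, we can do the same at both ends of $BZB$.
Cauchy-Schwarz then gives $|\tr BZB|\lesssim w^{d-i}e^i$.
\end{proof}

For $Z,Z'\in\SS^n$ define, with sums over nonnegative integers,
\begin{gather*}
Q_j(Z,Z'):=\sum_{a+b=j}\tr(M^aZM^bZ'),\qquad Q_j(Z):=Q_j(Z,Z),\\
\Theta(Z):=\sum_{a+b+c=k-3}\tr(M^aZM^bZM^cZ).
\end{gather*}
All terms of $Q_j(Z)$ are nonnegative.
These forms appear in the expansion
\begin{equation}\label{eq:taylor}
\tfrac1k\tr(M+Z)^k=\tfrac1k\tr M^k+\tr BZB+\tfrac12Q_{k-2}(Z)+\tfrac13\Theta(Z)+\cdots,
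\end{equation}
where the omitted terms have degree at least four in~$Z$.

\begin{lemma}\label{lem:forms}
For any $Z\in\SS^n$,
\[
Q_{k-2}(Z)\lesssim k\|BZ\|_F^2+\|Z\|^2,
\qquad
|\Theta(Z)|\lesssim k\|Z\|\bigl(Q_{k-2}(Z)+\|Z\|^2\bigr).
\]
\end{lemma}

\begin{proof}
We may assume $M=\diag(x_1,\dots,x_n)$.
Then $Q_j(Z)=\sum_{i,l}q_j(x_i,x_l)Z_{il}^2$, where $q_j(x,y):=\sum_{a+b=j}x^ay^b$.
If $\max(x,y)\ge\frac12$ then $q_j\le2q_{j+1}$, and otherwise $q_j\le(j+1)2^{-j}$.
Since $\|Z\|_F^2\le n\|Z\|^2$ and $kn2^{-k}\lesssim1$, we get
\begin{equation}\label{eq:shift}
Q_j(Z)\lesssim Q_{j+1}(Z)+\|Z\|^2\qquad\text{for } j\in\{k-3,k-2\}.
\end{equation}
The first claim follows, because $q_{k-1}(x,y)\le k(x^{k-1}+y^{k-1})$.

Let $j:=k-3$, which is even.
For $0\le b\le j/2$ put $z_b:=\|M^{j/2-b}ZM^b\|_F$.
The numbers $z_b^2$ are distinct terms of $Q_j(Z)$.
Take a term of $\Theta(Z)$, and rotate it cyclically so that $a$ is the largest exponent.
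Then $b,c\le j/2$, and
\[
|\tr(M^aZM^bZM^cZ)|
=\bigl|\tr\bigl((M^{j/2-b}ZM^b)\,Z\,(M^cZM^{j/2-c})\bigr)\bigr|
\le\|Z\|\,z_bz_c .
\]
Hence $|\Theta(Z)|\le3\|Z\|(\sum_bz_b)^2\le3k\|Z\|\,Q_{k-3}(Z)$.
We conclude by~\eqref{eq:shift}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:derivatives}]
From \eqref{eq:Mt} we get $M_1=\frac12(HM+MH)+\Phi(H)+T(E\otimes I)T^T$.
By \eqref{eq:taylor} and $K=I$,
\begin{subequations}
\begin{align}
f'(0)&=W\bullet H,\label{eq:d1}\\
f''(0)&=Q_{k-2}(M_1)+2\tr BM_2B+e^2,\label{eq:d2}\\
f'''(0)&=6\tr BM_3B+6\,Q_{k-2}(M_1,M_2)+2\,\Theta(M_1)-2\tr E^3.\label{eq:d3}
\end{align}
\end{subequations}
First take $E=0$.
Then $f(t)\ge\phi(\lambda+th)$, with equality at $t=0$.
This proves~(i).
It also gives $h^T\nabla^2\phi(\lambda)h\le f''(0)\lesssim kw^2$, by Lemmas~\ref{lem:coefficients} and~\ref{lem:forms}.

From now on take $E:=V^{-1}D\Sigma(\lambda)[h]V^{-T}$.
Then $V(I+tE)V^T$ is within $O(t^2)$ of the minimizer $\Sigma(\lambda+th)$.
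Hence $f(t)-\phi(\lambda+th)=O(t^4)$, and the first three derivatives of these two functions agree at $t=0$.

The key step is the lower bound on the Hessian.
Let $g(t)$ be obtained from $f(t)$ by replacing $I-tH$ with $e^{-tH}$, and $I+tE$ with $e^{tE}$.
Up to an affine function of $t$,
\[
g(t)=\tfrac1k\tr(T_tT_t^T)^k,
\qquad
T_t:=e^{tH/2}\;T\;e^{t(E\otimes I+I\otimes H)/2}.
\]
So $g$ is convex by~\ref{f:convex}.
The replacement changes the two matrix arguments by $\frac12t^2(H^2,E^2)+O(t^3)$.
The computation of \eqref{eq:d1} is valid for arbitrary symmetric $H$ and~$E$.
It shows that the gradients with respect to these two arguments, at $(I,I)$, are $-W$ and~$0$.
Therefore
\[
0\le g''(0)=f''(0)-W\bullet H^2 .
\]
Together with Lemma~\ref{lem:norms}, this completes~(ii).

Let $r:=\|h\|_\lambda$, so that $f''(0)=r^2$ and $w\le r$.
By \eqref{eq:d2} and Lemma~\ref{lem:coefficients},
\[
Q_{k-2}(M_1)+e^2\lesssim r^2+re .
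\]
Hence $e\lesssim r$, which is~(iv), and $Q_{k-2}(M_1)\lesssim r^2$.
The first and last terms of \eqref{eq:d3} are now $O(r^3)$.
Lemmas~\ref{lem:coefficients} and~\ref{lem:forms} give $Q_{k-2}(M_2)\lesssim kr^4$ and $|\Theta(M_1)|\lesssim kr^3$.
By Cauchy-Schwarz, $|Q_{k-2}(M_1,M_2)|\lesssim\sqrt k\,r^3$.
This proves~(iii).
\end{proof}

\begin{remark}
For diagonal data the two summands of $W$ coincide, and they are the Lewis weights.
In general they are not comparable, and both are used to bound the third derivative.
Convexity along geodesics is what shows that the Hessian controls both.
\end{remark}

\section{Low rank evaluation}\label{sec:factor}

By Theorem~\ref{thm:derivatives} we have $\nabla\phi(\lambda)=\cA(X)$ for the PSD matrix $X=L^{-T}WL^{-1}$.
Computing $W$ directly takes about $m$ products of $n\times n$ matrices.
We avoid them by replacing $X$ with a low rank matrix $YY^T$.
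The role of the Hessian is then played by
\[
G(Y):=\bigl(\tr(Y^TA_i\,S(\lambda)^{-1}A_jY)\bigr)_{i,j}\in\SS^m_+ .
\]
Up to scaling, this is the Gram matrix of the constraint gradients of the Burer-Monteiro problem, in the metric $S(\lambda)^{-1}$.
We measure the quality of a frame by $\Delta(\lambda,V):=F(\lambda,VV^T)-\phi(\lambda)$.

\begin{theorem}\label{thm:oracle}
There is an absolute constant $c_0>0$ with the following property.
Let $m\le n$, $2^{-k/4}\le\eta\le c_0$ and $0<\xi<\frac12$.
Suppose that we are given $\lambda\in\cD$ and $V$ with $\Delta(\lambda,V)\le c_0/k$.
Then a randomized procedure returns, with probability at least $1-\xi$, a matrix $V'$ with $\Delta(\lambda,V')\le\eta^2/k$ and a factor $Y\in\RR^{n\times p}$ with $p\lesssim m\sqrt k/\eta$, such that
\begin{subequations}\label{eq:oracle}
\begin{gather}
\|\cA(YY^T)-\nabla\phi(\lambda)\|^*_\lambda\lesssim\eta,
\qquad S(\lambda)\bullet YY^T\le3m,\label{eq:oracle1}\\
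\tfrac12w_\lambda(h)^2\le h^TG(Y)h\le2w_\lambda(h)^2\quad\text{for all }h.\label{eq:oracle2}
\end{gather}
\end{subequations}
The cost, including $\cA(YY^T)$ and $G(Y)$, is $O(n^\omega)+m^{\omega-1}n^2\,(k\eta^{-1}\log\frac1\xi)^{O(1)}$.
\end{theorem}

We first study the minimization over $\Sigma$.
For positive definite $P\in\SS^m$ let
\[
\Psi(P):=\tr P-m-\log\det P .
\]
The numbers $\Psi(P)$, $\|P-I\|_F^2$ and $\|\log P\|_F^2$ agree up to constant factors whenever one of them is below a small absolute constant.

\begin{lemma}\label{lem:sandwich}
In any frame, and for any $E\succ0$,
\begin{equation}\label{eq:sandwich}
K\bullet(E-I)\;\le\;F(\lambda,VEV^T)-F(\lambda,VV^T)+\log\det E\;\le\;\tfrac1kK\bullet(E^k-I).
\end{equation}
Consequently, with $\Delta:=\Delta(\lambda,V)$ and $d:=\dist(VV^T,\Sigma(\lambda))$:
\begin{enumerate}[label=(\roman*)]
\item $\Psi(K)/k\le\Delta\le\Psi(K)$;
\item $d^2\lesssim\Delta$ if $\Delta\le c_0$, and $\Delta\le kd^2$ if $kd\le1$.
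\end{enumerate}
\end{lemma}

\begin{proof}
The left inequality is the convexity of the first term of~\eqref{eq:inner}.
For the right one, \ref{f:lt} gives
\[
\tr\bigl(T(E\otimes I)T^T\bigr)^k\le\tr\bigl(M^{k-1}T(E^k\otimes I)T^T\bigr)=K\bullet E^k,
\]
with equality at $E=I$.
Now subtract $\log\det E$ throughout \eqref{eq:sandwich} and minimize over~$E$.
The left side has minimum $-\Psi(K)$, at $E=K^{-1}$.
The right side has minimum $-\Psi(K)/k$, at $E=K^{-1/k}$.
This is~(i).
Next apply \eqref{eq:sandwich} in an optimal frame $V_*$, with $VV^T=V_*EV_*^T$.
We get $\Psi(E)\le\Delta\le\Psi(E^k)/k$.
This gives~(ii), since $d=\|\log E\|_F$ and $e^x-1-x\le x^2$ for $|x|\le1$.
\end{proof}

\begin{remark}
By the same proof, the update $V\gets VK^{-1/(2k)}$ multiplies $\Delta$ by at most $1-1/k$, from any starting point.
So the barrier can also be evaluated deterministically to high accuracy.
\end{remark}

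If $\Delta\le c_0/k$ and $c_0$ is small, then $K\preceq2I$ by~(i).
As in Lemma~\ref{lem:norms}, this implies
\begin{equation}\label{eq:near}
\tr M^k\le2m,\qquad \|M\|\le2,\qquad \tr M^{k-1}\le5m .
\end{equation}
The next lemma shows that a nearly optimal frame can replace the optimal one.

\begin{lemma}\label{lem:stable}
Let $2^{-k/4}\le\eta\le c_0$, and take a frame with $\Delta\le\eta^2/k$.
Then $\sqrt{\tr W}\le\sqrt{2m}+O(\eta)$, and for any $h$, with $w:=w_\lambda(h)$,
\[
|u|\lesssim w,\qquad
|W\bullet H-h\cdot\nabla\phi(\lambda)|\lesssim\eta w,\qquad
|W\bullet H^2-w^2|\lesssim\eta w^2 .
\]
\end{lemma}

\begin{proof}
Write $\Sigma(\lambda)=VE^{-1}V^T$.
We mark with a star the optimal frame given by $V_*:=VE^{-1/2}$ and the same~$L$.
Then $T=T_*(E^{1/2}\otimes I)$.
Since $K_*=I$, we have $M_*^{k-1}\bullet(M-M_*)=\tr E-m$, and so
\[
\Delta=\tfrac1k\bigl(\tr M^k-\tr M_*^k-k\,M_*^{k-1}\bullet(M-M_*)\bigr)+\Psi(E).
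\]
We use two inequalities, valid for $x,y\ge0$:
\begin{gather*}
x^k-y^k-ky^{k-1}(x-y)\ge(x^{k/2}-y^{k/2})^2,\\
(x^{(k-1)/2}-y^{(k-1)/2})^2\le2(x^{k/2}-y^{k/2})^2+2^{1-k}.
\end{gather*}
The first reduces to Bernoulli's inequality with exponent $k/2$.
For the second, distinguish whether $\max(x,y)\ge\frac12$.
Evaluate them at pairs of eigenvalues of $M$ and $M_*$, weight each pair by the squared inner product of its unit eigenvectors, and sum.
The weights add up to~$n$, so
\[
\|M^{k/2}-M_*^{k/2}\|_F^2\le\eta^2,\qquad
\|B-B_*\|_F^2\le2\eta^2+n2^{1-k}\lesssim\eta^2 .
\]
We also get $\Psi(E)\le\Delta$, so $\|E^{1/2}-I\|_F\lesssim\eta$.
Hence $|u|=|E^{-1/2}u_*|\lesssim w$.

Now $W=JJ^T$ for $J:=[M^{k/2}\ \ \bar A_1B\ \cdots\ \bar A_mB]$.
By \eqref{eq:near} and $K_*=I$,
\begin{gather*}
\sum_j\|\bar A_j(B-B_*)\|_F^2\le2\|B-B_*\|_F^2,\\
\sum_j\|(\bar A_j-\bar A_{j*})B_*\|_F^2=\|E^{1/2}-I\|_F^2 .
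\end{gather*}
Thus $\|J-J_*\|_F\lesssim\eta$.
Theorem~\ref{thm:derivatives} gives $\|J_*\|_F^2=2m$, $\|HJ_*\|_F=w$ and $\|H\|\lesssim w$.
The remaining claims follow by expanding $JJ^T$ around $J_*$.
\end{proof}

The last ingredient compresses a wide factor $P\in\RR^{n\times N}$.
Fix $s\ge1$, and draw independent standard Gaussian matrices $\Omega_1\in\RR^{n\times s}$, $\Omega_2\in\RR^{N\times s}$.
Let the columns of $U$ be an orthonormal basis of the range of $P^T\Omega_1$, and set
\[
\comp(P):=\bigl[\,PU\quad s^{-1/2}P(I-UU^T)\Omega_2\,\bigr].
\]
This matrix has at most $2s$ columns, and it only uses $P$ through products.
The following vector-valued form of the bounds in~\cite{Hutch,PCK} is proved in Appendix~\ref{sec:compress}.

\begin{lemma}\label{lem:compress}
Let $\cZ$ be a finite family in $\SS^n$ with $\sum_{Z\in\cZ}Z^2\preceq\alpha I$.
Then $Y:=\comp(P)$ satisfies
\[
\mathbb E\sum_{Z\in\cZ}\bigl(Z\bullet(YY^T-PP^T)\bigr)^2\le6\alpha\,\|P\|_F^4/s^2 .
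\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:oracle}]
In a frame with $\Delta\le c_0/k$, let $\cZ$ consist of $I$, the matrices $\bar A_i$, and the matrices $\frac12(\bar A_i\bar A_j+\bar A_j\bar A_i)$ for all ordered pairs $(i,j)$.
Put $\|X\|_\cZ^2:=\sum_{Z\in\cZ}(Z\bullet X)^2$.
Any square matrix $P$ satisfies $(P+P^T)^2\preceq2(PP^T+P^TP)$.
Also $\Phi(Z)^2\preceq\|T\|^2\Phi(Z^2)$.
So \eqref{eq:near} gives
\[
\sum_{Z\in\cZ}Z^2\preceq I+M+\Phi(M)\preceq7I,
\qquad
\sum_{Z\in\cZ}\Phi(Z)^2\preceq28I .
\]
Hence Lemma~\ref{lem:compress} applies to both $\cZ$ and $\Phi(\cZ)$.
Let $\zeta$ be a small constant multiple of $\eta/\sqrt k$, and let $s$ be a large constant multiple of $m/\zeta$.

We will use the usual amplification.
Suppose that an estimate is within $\zeta/3$ of its target in $\|\cdot\|_\cZ$, with probability $0.9$.
Draw $O(\log(1/\xi'))$ independent copies, and keep one that is within $2\zeta/3$ of more than half of them.
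With probability $1-\xi'$ it exists and is within $\zeta$ of the target.
We take for $\xi'$ the number $\xi$ divided by the number of uses.

\emph{Improving the frame.}
Let $Y_1:=\comp(B)$ and $\hat K_{ij}:=(\bar A_iY_1)\bullet(\bar A_jY_1)$.
As $\|B\|_F^2\le5m$, Lemma~\ref{lem:compress}, Markov's inequality and amplification give $\|\hat K-K\|_F\le\zeta$.
We update
\[
V\gets VE^{1/2},\qquad E^{1/2}:=I-\tfrac1{2k}(\hat K-I).
\]
Let $K':=E^{-k}$.
Since $(1-\frac x{2k})^{-2k}=1+x+O(x^2)$ uniformly in $k$, we have $\|K'-K\|_F\lesssim\zeta+\Psi(K)$.
By \eqref{eq:sandwich}, the change in $\Delta$ is at most
\[
\tfrac1k\bigl(\Psi(K'^{-1/2}KK'^{-1/2})-\Psi(K)\bigr)
\le\tfrac1k\bigl(O(\zeta^2+\Psi(K)^2)-\Psi(K)\bigr).
\]
Here $\Delta\le\Psi(K)\le c_0$.
For small $c_0$, the new value of $\Delta$ is thus at most $(1-\frac1{2k})\Delta+O(\zeta^2/k)$.
So the bound $\Delta\le c_0/k$ persists, and $O(k\log(1/\eta))$ rounds reach $\Delta\le\eta^2/k$.
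This gives~$V'$.

\emph{Computing the factor.}
In the final frame let
\[
Y_1:=\comp(B),\qquad
Y_2:=\comp([\bar A_1Y_1\ \cdots\ \bar A_mY_1]),\qquad
Y_3:=\comp(BT),
\]
and $\bar Y:=[Y_2\ Y_3]$.
Then $\bar Y\bar Y^T-W$ is the sum of
\[
\Phi(Y_1Y_1^T-M^{k-1}),\qquad Y_2Y_2^T-\Phi(Y_1Y_1^T),\qquad Y_3Y_3^T-M^k .
\]
By Lemma~\ref{lem:compress}, the first and third terms have seminorm at most $\zeta/9$, each with probability $0.99$.
Since $I\in\cZ$, the bound on the first term implies $\tr\Phi(Y_1Y_1^T)\le3m$.
Conditionally on this, the lemma bounds the second term in the same way.
After amplification, $\|\bar Y\bar Y^T-W\|_\cZ\le\zeta\le\eta$.

We return $Y:=L^{-T}\bar Y$.
Then
\begin{gather*}
S(\lambda)\bullet YY^T=I\bullet\bar Y\bar Y^T,\qquad
h\cdot\cA(YY^T)=H\bullet\bar Y\bar Y^T,\\
h^TG(Y)h=H^2\bullet\bar Y\bar Y^T .
\end{gather*}
Replacing $\bar Y\bar Y^T$ by $W$ changes these by at most $\eta$, $\eta|u|$ and $\eta|u|^2$.
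So \eqref{eq:oracle} follows from Lemma~\ref{lem:stable} and $w_\lambda(h)\le\|h\|_\lambda$, for small~$c_0$.

\emph{Cost.}
Forming $S(\lambda)$, its Cholesky factor $L$, and $L^{-1}$ costs $O(mn^2+n^\omega)$.
The matrices $\bar A_j,M,B,W$ are never formed.
To apply $T^T$ to $O(s)$ vectors, we multiply by $L^{-T}$, then by the stacked matrices $A_i$, then by $L^{-1}$, and we combine the $m$ results using~$V$.
We apply $T$ in the reverse order, and $B$ through $k-1$ products with $T$ or $T^T$.
The remaining work consists of products of the resulting thin matrices, and of factorizations of size $O(s)$.
Up to powers of $k/\eta$, each product has all three dimensions at least $m$, and the product of its dimensions is $O(m^2n^2)$.
Cutting it into $m\times m$ blocks gives the cost $O(m^{\omega-1}n^2)$.
\end{proof}

\section{General SDPs}\label{sec:general}

We return to \eqref{eq:sdp}, with no assumption of independence or strict feasibility.
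The infeasibility of $X$ is measured by
\[
\viol(X):=\sum_{i\le m_1}|b_i-A_i\bullet X|+\sum_{i>m_1}(b_i-A_i\bullet X)_+ .
\]

\begin{theorem}\label{thm:main}
Let $m\le n$, and scale the data so that $\|C\|\le1$ and $\|A_i\|\le1$.
Suppose that we are given $R>0$ such that \eqref{eq:sdp} has an optimal solution of trace at most~$R$.
For any $0<\varepsilon<\frac12$, a randomized algorithm finds, with probability $0.99$, a factor $Y$ with
\[
C\bullet YY^T\le\val+\varepsilon R,\qquad \viol(YY^T)\le\varepsilon R .
\]
It takes $O(\sqrt m\,\log^3n\,\log(n/\varepsilon))$ iterations, each of cost $\tO(n^\omega+m^{\omega-1}n^2)$.
All its primal iterates are factors with $O(m\log^4n)$ columns.
\end{theorem}

\begin{example}[Few quadratic constraints]
Take a quadratic program on the unit ball of $\RR^n$, with $m\le\sqrt n$ dense quadratic constraints.
Its SDP relaxation has trace at most~$2$.
Omitting logarithmic factors, the running times are:
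\[
\begin{array}{ll}
\text{cutting planes \cite{LSW,JLSW}:} & m\,(n^\omega+mn^2),\\[1pt]
\text{interior points \cite{JKLPS}:} & \sqrt n\,(n^\omega+mn^2),\\[1pt]
\text{Theorem \ref{thm:main}:} & \sqrt m\,(n^\omega+m^{\omega-1}n^2).
\end{array}
\]
The last bound is smaller than the other two by a factor of at least $m^{5/2-\omega}$.
The gain is $\sqrt m$ when $m^{\omega-1}\le n^{\omega-2}$.
\end{example}

\begin{remark}
We may apply the rank reduction of~\cite{Barvinok,Pataki} to the small matrices $Y^TCY$ and $Y^TA_iY$.
This gives a factor of rank $r$, with $\tau(r)\le m+1$, that has the same cost and constraint values.
So we obtain an approximate global solution of the Burer-Monteiro problem for every $p$ with $\tau(p)>m$, and for every~$C$.
\end{remark}

The algorithm follows the path $\nabla\phi(\lambda)=tb$ of an auxiliary problem.
Each iteration computes a factor $Y$ by Theorem~\ref{thm:oracle}, and corrects the multipliers by its infeasibility:
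\begin{equation}\label{eq:step}
\lambda\gets\lambda-\tfrac1{2\beta}\,G(Y)^{-1}\bigl(\cA(YY^T)-tb\bigr),
\qquad
t\gets(1+\eta/\sqrt m)\,t .
\end{equation}
Here $\beta\ge k$ is a fixed multiple of $k$ such that $\kappa\le\beta$ and $\|h\|_\lambda^2\le\beta\,w_\lambda(h)^2$.
For a small absolute constant $a>0$, we set
\[
\delta:=a/\beta^2,\qquad \eta:=\beta\delta^2=a\delta/\beta .
\]
The constants hidden in the next two proofs do not depend on~$a$.
We say that $(\lambda,V,t)$ is \emph{centered} if
\[
\|\nabla\phi(\lambda)-tb\|^*_\lambda\le\delta
\qquad\text{and}\qquad
\Delta(\lambda,V)\le c_0/k .
\]
In the next two lemmas we are in the setting of Theorem~\ref{thm:oracle}, the triple $(\lambda,V,t)$ is centered, and $V',Y$ are the result of a successful call.

\begin{lemma}\label{lem:step}
Let $(\lambda+h,t')$ be the update~\eqref{eq:step}.
Then $\|h\|_\lambda\le2\delta$, and $(\lambda+h,V',t')$ is centered.
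\end{lemma}

\begin{proof}
By \eqref{eq:oracle2} and Theorem~\ref{thm:derivatives}(ii),
\begin{equation}\label{eq:precond}
\nabla^2\phi(\lambda)\preceq2\beta\,G(Y)\preceq4\beta\,\nabla^2\phi(\lambda).
\end{equation}
Together with \eqref{eq:oracle1}, this gives $\|h\|_\lambda\le\delta+O(\eta)\le2\delta$ and
\[
\|\nabla\phi(\lambda)+\nabla^2\phi(\lambda)h-tb\|^*_\lambda\le\bigl(1-\tfrac1{4\beta}\bigr)\delta+O(\eta).
\]
Since $\|tb\|_\lambda^*\le\sqrt{2m}+\delta$, replacing $t$ by $t'$ adds $O(\eta)$.
By \eqref{eq:sc}, the linearization error and the change of norm add $O(\beta\delta^2)=O(\eta)$.
So the new residual is at most $(1-\frac1{4\beta}+\frac{O(a)}\beta)\delta\le\delta$.

By Theorem~\ref{thm:derivatives}(iv), \eqref{eq:sc1} and \ref{f:dist}, we have $\dist(\Sigma(\lambda),\Sigma(\lambda+h))\lesssim\delta$.
Lemma~\ref{lem:sandwich}(ii) gives $\dist(V'V'^T,\Sigma(\lambda))\lesssim\eta$.
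By the triangle inequality and the same lemma, $\Delta(\lambda+h,V')\lesssim k\delta^2$.
This is below $c_0/k$ for small~$a$.
\end{proof}

Each factor can be made feasible without increasing its rank.

\begin{lemma}\label{lem:feasible}
With $j$ steps, each no more expensive than an iteration, we can compute $Y'$ of the same size as $Y$ such that $S(\lambda)\bullet Y'Y'^T\le4m$ and
\[
\|\cA(Y'Y'^T)-tb\|^*_\lambda\le2^{-j}.
\]
\end{lemma}

\begin{proof}
Write $G:=G(Y)$, $\bar Y:=L^TY$ and $|h|_G:=(h^TGh)^{1/2}=\|H\bar Y\|_F$.
Let $v:=tb-\cA(YY^T)$ and $\sigma:=|G^{-1}v|_G$.
We have $\|v\|^*_\lambda\le2\delta$, so $\sigma\le2\delta\sqrt{2\beta}\le\frac18$ by~\eqref{eq:precond}.
Consider
\[
Y(h):=Y+\tfrac12S(\lambda)^{-1}\cA^*(h)Y=L^{-T}(I+\tfrac12H)\bar Y .
\]
Then $\cA(Y(h)Y(h)^T)-tb=Gh+q(h,h)-v$, where the bilinear map $q$ is given by $h_0\cdot q(h_1,h_2)=\frac14\tr(\bar Y^TH_1H_0H_2\bar Y)$.
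Since $\|H_0\|^2\le8w_\lambda(h_0)^2\le16|h_0|_G^2$, we have
\[
|G^{-1}q(h_1,h_2)|_G\le|h_1|_G\,|h_2|_G .
\]
So $h\mapsto G^{-1}(v-q(h,h))$ maps the ball $|h|_G\le2\sigma$ to itself, with Lipschitz constant at most $4\sigma\le\frac12$.
Let $h$ be its $j$-th iterate starting from $0$, and put $Y':=Y(h)$.
The residual has norm at most $2^{-j}\sigma$ in the norm dual to $|\cdot|_G$.
This suffices, because $G\preceq2\nabla^2\phi(\lambda)$.
Finally, $S(\lambda)\bullet Y'Y'^T=\|\bar Y+\frac12H\bar Y\|_F^2\le(\sqrt{3m}+\sigma)^2\le4m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Rescale $X$ and $b$ so that $R=1$, and let $X^*$ be optimal with $\tr X^*\le1$.
We may assume $|b_i|\le1$ for all~$i$.
Indeed, this can only fail for an inequality with $b_i<-1$, and raising $b_i$ to $-1$ keeps $X^*$ feasible.

\emph{Auxiliary problem.}
Let $\gamma:=3/\varepsilon$ and $\rho:=\gamma n^c$, for a large absolute constant~$c$.
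We add a variable $\lambda_0$, and consider the box $\mathcal B$ given by
\[
\lambda_0\in[0,2\rho],\qquad
\lambda_i\in[-\gamma,\gamma]\ \ (1\le i\le m_1),\qquad
\lambda_i\in[0,\gamma]\ \ (i>m_1).
\]
Let $S'(\lambda)$ be the block diagonal matrix formed by $C-\sum_{i\ge1}\lambda_iA_i+\lambda_0I_n$ and the scalar slacks of $\mathcal B$, where the slack $2\rho-\lambda_0$ is repeated $n+1$ times.
It has size $n'\le6n$ and depends on $m':=m+1$ variables.
Its coefficient matrices are linearly independent.
Let $\cA'$ be the corresponding linear map, and let $b':=(-1,b)$.
If $S'(\lambda)\succeq0$, pairing the first block with $X^*$ gives
\begin{equation}\label{eq:weak}
b'\cdot\lambda\le\val .
\end{equation}
We run \eqref{eq:step} on the primed data.
We take the smallest odd $k$ with $2^k\ge32n'^2$ and $2^{-k/4}\le\eta$.
As $\eta$ is of order $k^{-3}$, we have $2^k=O(n^2)$.
The factors have $O(mk^{7/2})$ columns.

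\emph{Starting point.}
Let $\lambda^\circ$ be the center of $\mathcal B$, and let $r_i$ be the half-width of its $i$-th side.
Put $n_0:=2n+2$, and $n_i:=2$ for $i\ge1$.
Consider the frame given by $L:=S'(\lambda^\circ)^{1/2}$ and $V:=\diag(r_in_i^{-1/(2k)})$.
It suffices to compute $V$ to relative accuracy $\gamma/\rho$.
In operator norm,
\[
\bar A_i=n_i^{-1/(2k)}D_i+O(m\gamma/\rho),
\]
where the $D_i$ are diagonal matrices with disjoint supports, and $D_i$ has $n_i$ entries $\pm1$ and trace zero.
Without the error terms we would have $K=I$ and $W\bullet\bar A_i=0$.

The numbers $K_{ij}$ and $W\bullet\bar A_i$ are sums of at most two traces of products.
Each product has at most $2k+1$ factors, taken from $T,T^T,\bar A_l,I\otimes\bar A_l$, of norm at most~$2$.
Since $2^k=O(n^2)$, the error terms change these numbers by at most $n^{O(1)}\gamma/\rho$.
For large $c$ we get $\Delta\le\Psi(K)\le\eta^2/k$, and $|W\bullet H|\le\eta|u|$ for all~$h$.
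Lemma~\ref{lem:stable} now gives $\|\nabla\phi(\lambda^\circ)\|^*_{\lambda^\circ}\lesssim\eta$ and $\|b'\|^*_{\lambda^\circ}\lesssim|V^Tb'|\lesssim\rho\sqrt{m'}$.
So $(\lambda^\circ,V,t)$ is centered for $t=\eta/(\rho\sqrt{m'})$, provided that $a$ is small.

\emph{Following the path.}
By Lemma~\ref{lem:step}, after $N=O(k^3\sqrt m\log(n/\varepsilon))$ iterations we reach a centered triple $(\lambda,V,t)$ with $t\ge5m'/\varepsilon$.
We call Theorem~\ref{thm:oracle} once more.
All calls use $\xi:=0.01/(N+1)$, so they all succeed with probability $0.99$.

If $h$ is a difference of two points of $\mathcal B$, then $\|H\|\lesssim1$ at $\lambda^\circ$.
Hence $\|h\|_{\lambda^\circ}^2\lesssim km$ by Theorem~\ref{thm:derivatives}.
Each iteration at most doubles the local norm, by~\eqref{eq:sc1}.
So $\|\mu-\lambda\|_\lambda\le2^j$ for all $\mu\in\mathcal B$, with $j=O(N)$.
Apply Lemma~\ref{lem:feasible} with this $j$, and put $X':=Y'Y'^T/t$.
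We output the matrix $Y$ formed by the first $n$ rows of $Y'/\sqrt t$.

\emph{Accuracy.}
For any $\mu\in\mathcal B$, Lemma~\ref{lem:feasible} and \eqref{eq:weak} give
\begin{align*}
S'(\mu)\bullet X'&=S'(\lambda)\bullet X'-(\mu-\lambda)\cdot\cA'(X')\\
&\le(4m'+1)/t-b'\cdot(\mu-\lambda)\;\le\;\varepsilon+\val-b'\cdot\mu .
\end{align*}
Let $X:=YY^T$, which is the first diagonal block of~$X'$.
The scalar blocks contribute nonnegative terms to the left side.
Dropping them and maximizing over $\mu\in\mathcal B$, we obtain
\[
C\bullet X+\gamma\viol(X)+2\rho\,(\tr X-1)_+\le\val+\varepsilon .
\]
In particular $C\bullet X\le\val+\varepsilon$.
Since $\val\le1$ and $C\bullet X\ge-1-(\tr X-1)_+$, we also get $\viol(X)\le(2+\varepsilon)/\gamma\le\varepsilon$.
\end{proof}

\appendix
\section{Compression of a factor}\label{sec:compress}

Here we prove Lemma~\ref{lem:compress}.
The idea of removing a random low rank part before sampling is from~\cite{Hutch}.
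We bound the remainder one column at a time, as in the analysis of randomly pivoted Cholesky~\cite{CETW}.

\begin{proof}[Proof of Lemma~\ref{lem:compress}]
Let $\Pi_l$ be the orthogonal projector onto the span of the first $l$ columns of $P^T\Omega_1$, and let $R_l:=P(I-\Pi_l)P^T$.
Conditionally on $\Omega_1$, we have $YY^T-PP^T=\frac1s\sum_{i\le s}y_iy_i^T-R_s$, with independent $y_i\sim N(0,R_s)$.
So $Z\bullet(YY^T-PP^T)$ has mean zero and variance
\[
\tfrac2s\tr(ZR_sZR_s)\le\tfrac2s\,Z^2\bullet R_s^2 .
\]
The sum over $\cZ$ is at most $\frac{2\alpha}s\|R_s\|_F^2$.
It remains to show that $\mathbb E\|R_s\|_F^2\le3\|P\|_F^4/s$.

Condition on the first $l$ columns of $\Omega_1$, let $g$ be the next one, and suppose that $R:=R_l\ne0$.
Then $R_{l+1}=R-Rgg^TR/(g^TRg)$.
By Cauchy-Schwarz,
\[
\mathbb E[\tr R-\tr R_{l+1}]
=\mathbb E\,\frac{g^TR^2g}{g^TRg}
\ge\frac{(\mathbb E\,g^TR^2g)^2}{\mathbb E[(g^TR^2g)(g^TRg)]}
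=\frac{(\tr R^2)^2}{\tr R^2\tr R+2\tr R^3}.
\]
This is at least $\|R_l\|_F^2/(3\|P\|_F^2)$, because $\tr R^3\le\tr R^2\tr R$ and $\tr R\le\|P\|_F^2$.
Moreover $R_l\succeq R_s\succeq0$, so $\|R_l\|_F\ge\|R_s\|_F$.
The $s$ decrements of the trace add up to at most $\|P\|_F^2$, and the claim follows.
\end{proof}

\end{document}
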